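\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Word maps in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the image of any nontrivial word map on $\SL_n(\CC)$, $n \ge 4$, has a complement of codimension at least two. We also determine all the semisimple groups with no factor of type $A_2$ that have this property: they are those with no direct factor $\Sp_{2n}$.
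\end{abstract}

\maketitle

\subsection{Introduction}
Let $G$ be a connected semisimple group over an algebraically closed field of characteristic zero and $w$ be a nontrivial element of the free group $F_d$. Borel \cite{Bo} proved that the word map $w: G^d \to G$ is dominant. We will show that the complement of its image has codimension at least two, provided that $G$ has no simple factor of type $A_2$ and no direct factor $\Sp_{2n}$, $n \ge 1$ (Theorem \ref{thm-main}). The second condition is necessary, and the bound two is sharp in general. There is no condition on $w$, and the rank of $G$ need not be large in terms of $w$.

This settles, outside type $A_2$, the codimension one part of the surjectivity problem for word maps on adjoint groups \cite[Question 2.1]{GKP2}. We do not settle the full problem, and in type $A_2$ we obtain only a restriction on the divisors that could be missed.

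Bandman and Zarhin \cite{BZ} proved that every regular semisimple element of $\SL_2$ is a value of $w$. Gordeev, Kunyavski\u{\i} and Plotkin \cite[Theorem 2.8]{GKP1} extended this to the simple groups that are not of type $A_r$ ($r>1$), $D_{2k+1}$ or $E_6$. For the excluded types, which are the main concern here, we know of no earlier bound on the codimension beyond Borel's that holds for all words. Elements that are not semisimple have been treated for special words. For example, $w$ is surjective on $\PGL_2$ if it is outside the second derived subgroup of $F_d$ \cite{BZ} or is a double commutator \cite{JS}. See \cite{AS} for recent bounds on the images of words with constants.

\subsection{Semisimple groups and word maps}
All the groups and maps in question are defined over $\bar{\mathbb Q}$, so we may and do work over $\CC$. We will use the following known facts.

\medskip\noindent
\textbf{Fact 1.}
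The map $w: G^d \to G$ is dominant, \cite{Bo} (see also \cite{La}).

\medskip\noindent
\textbf{Fact 2.}
If $G$ is simply connected, then $\CC[G^d]$ is factorial and its units are constant, \cite{Po}. Hence every factor of a nonzero function invariant under simultaneous conjugation is again invariant. Also $G^d$ is the image of an affine space, since it is generated by root subgroups.

\medskip\noindent
\textbf{Fact 3.}
Let $G$ be simply connected, with maximal torus $T$ and Weyl group $W$, and let $\chi: G \to T/W$ be the quotient by conjugation. Then $T/W$ is an affine space. The regular elements in a fiber of $\chi$ form one conjugacy class, which is dense in that fiber. An element $g$ is regular if and only if $\chi$ is a submersion at $g$. If $g=su$ is the Jordan decomposition, this holds if and only if $u$ is regular in $Z_G(s)^0$, \cite{St}.

\medskip\noindent
\textbf{Fact 4.}
The trace of a word in $A, B \in \SL_2$ is a polynomial with integer coefficients in $(x,y,z)=(\tr A, \tr B, \tr AB)$. Set
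$$K=x^2+y^2+z^2-xyz-4.$$
A real triple with $K>0$ or $\max(|x|,|y|,|z|)>2$ comes from a pair in $\SL_2(\RR)$. A real triple with $K<0$ and $\max(|x|,|y|,|z|)<2$ comes from a pair in $\SU_2$, \cite[Section 4]{Go}.

\subsection{Notations}
We say that a dominant morphism $f: V \to Y$ {\it omits} a prime divisor $C \subset Y$ if $f(V) \cap C$ is not dense in $C$. Since $f(V)$ is constructible, its complement has codimension at least two if and only if $f$ omits no divisor. The divisors omitted by a product $f \times f': V \times V' \to Y \times Y'$ are the $C \times Y'$ with $C$ omitted by $f$ and the $Y \times C'$ with $C'$ omitted by $f'$.

Conjugate words have the same image. So we assume that
$$w=x_{j_1} \cdots x_{j_N}$$
is cyclically reduced, where $j_l \in \{\pm 1, \dots, \pm d\}$ and $x_{-i}=x_i^{-1}$.

Set $V_n=\SL_n^d$. Let $Y_n \cong \Af^{n-1}$ be the space of polynomials
$$X^n-c_1 X^{n-1}+c_2 X^{n-2}-\cdots+(-1)^n.$$
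We denote by $f_n: V_n \to Y_n$ the map that sends $x$ to the characteristic polynomial of $w(x)$. It is dominant by Fact 1. We write $t$ for the coordinate on $Y_2$ and also for the function $\tr w$ on $V_2$. On a product of two copies of $Y_2$ or $V_2$ we write $t$ and $t'$.

For $1 \le a \le n-1$, we embed $V_a \times V_{n-a}$ in $V_n$ by block diagonal matrices. Multiplication of polynomials is a finite morphism $m_a: Y_a \times Y_{n-a} \to Y_n$. Its image $H_a=H_{n-a}$ consists of the polynomials having $a$ roots with product $1$. It is a prime divisor, and $f_n$ does not omit it. For $a \ne 2, n-2$, let $Z_a \subset Y_n$ be the set of polynomials whose roots can be ordered so that
$$\lambda_1 \lambda_2=1, \qquad \lambda_2 \lambda_3 \cdots \lambda_{a+1}=1.$$
For $n \ge 3$, this is closed and irreducible of dimension $n-3$. Notice that $Z_1=Z_{n-1}$ consists of the polynomials divisible by $(X-1)^2$.

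\subsection{Degrees at infinity}
Let $L$ be a connected semisimple group and $\nu$ be a cocharacter of $L$. For a nonzero $h \in \CC[L^d]$, we regard
$$h\bigl(a_1 \nu(s) b_1, \dots, a_d \nu(s) b_d\bigr), \qquad a_i, b_i \in L,$$
as a Laurent polynomial in $s$ over $\CC[L^{2d}]$. We denote its degree by $\deg_\nu h$ and call its top coefficient the {\it leading coefficient} of $h$. Substitutions of this kind are standard in the study of words, see for example \cite{To}. The degree has the following properties.

\begin{enumerate}
\item[(i)]
We have $\deg_\nu(h h')=\deg_\nu h+\deg_\nu h'$.
\item[(ii)]
If $L$ is simple, $\nu$ is nontrivial and $h$ is not constant, then $\deg_\nu h>0$.
\item[(iii)]
Let $\phi: L \to L'$ be a homomorphism and $h \in \CC[L'^d]$ with $\phi^* h \ne 0$. Then $\deg_\nu \phi^* h \le \deg_{\phi \circ \nu} h$. If equality holds for $h$, then it holds for every factor of $h$.
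\item[(iv)]
If the weights of $\nu$ on a representation $U$ of $L$ lie in $[-e, e]$, then $\deg_\nu \tr(w, U) \le eN$.
\end{enumerate}

Only (ii) needs a comment. The span of the left and right translates of $h$ consists of functions of degree at most $\deg_\nu h$. It contains all the matrix coefficients of some nontrivial irreducible representation of $L^d$, and $(\nu, \dots, \nu)$ has a positive weight on that representation.

For $2k \le n$, we will use the cocharacter
$$\nu_k(s)=\diag(s I_k, s^{-1} I_k, I_{n-2k})$$
of $\SL_n$. By (iv), $\deg_{\nu_k}(c_j \circ f_n) \le \min(j, k, n-j) N$.

\begin{lem} \label{lem-sl2}
The function $t$ on $V_2$ has $\deg_{\nu_1} t=N$.
\end{lem}

\begin{proof}
Let $M_j$ be the coefficient of $s$ in $x_j$, where $x_i=a_i \nu_1(s) b_i$. Thus $M_i=a_i E_{11} b_i$ and $M_{-i}=b_i^{-1} E_{22} a_i^{-1}$. These matrices have rank one, and the kernel of $M_j$ is the image of $M_{-j}$. For general $a_i, b_i$, the $2d$ images are distinct. Since $w$ is cyclically reduced,
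$$\kappa=\tr(M_{j_1} \cdots M_{j_N})$$
is then nonzero. This is the coefficient of $s^N$ in $t$.
\end{proof}

The next lemma is the ramification count that underlies the $abc$ theorem for polynomials.

\begin{lem} \label{lem-count}
Let $\phi: \SL_2 \times \SL_l \to \SL_n$ be a homomorphism, $\nu=\phi \circ (\nu_1, 1)$, and $h \in \CC[V_n]$ with $\phi^* h \ne 0$. Let $\Phi \in \CC[Y_2 \times Y_l]$ be squarefree, of degree $q$ in $t$. Suppose that $\phi^* h$ vanishes wherever $\Phi \circ (f_2 \times f_l)$ does. Then $\deg_\nu h \ge (q-1) N$. If $\Phi$ has no factor $t-t_0$ with $t_0 \in \CC$, then $\deg_\nu h \ge qN$.
\end{lem}

\begin{proof}
Fix general $a_i, b_i \in \SL_2$ and set $x(s)=(a_i \nu_1(s) b_i)_i$. Since $\nu_1^{-1}$ is conjugate to $\nu_1$, the extreme exponents of $\tau(s)=t(x(s))$ are $\pm N$. So $\tau: \CC^* \to \CC$ is finite of degree $2N$, and its derivative has $2N$ zeros in $\CC^*$, counted with multiplicity.

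Now take a general $y \in V_l$. The polynomial $\Phi(t, f_l(y))$ has $q$ distinct roots, and they have at least $2qN-2N$ preimages under $\tau$. If $\Phi$ has no factor $t-t_0$, then none of these roots is a critical value of $\tau$, and there are $2qN$ preimages. All the preimages are zeros of the nonzero Laurent polynomial $\phi^* h(x(s), y)$, whose exponents lie between $-\deg_\nu h$ and $\deg_\nu h$.
\end{proof}

\subsection{Leading coefficients for $\SL_4$}
We need to distinguish $w$ from $w^{-1}$ at infinity. For this we use the real form $\SL_2(\RR)$, in which an elliptic element and its inverse rotate in opposite directions.

\begin{lem} \label{lem-ell}
There exists $A \in \SL_2(\RR)^d$ with $|\tr w(A)|<2$.
\end{lem}

\begin{proof}
By embedding $F_d$ in $F_2$, we may assume that $d=2$. Let $p(x,y,z)$ be the trace polynomial of $w$. It is not constant. The polynomial $K$ in Fact 4 is irreducible, and we write $p-2=K^e q$ with $q$ real and prime to $K$.

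Suppose that the lemma is false. Since $\SL_2(\RR)$ is connected, $\tr w \ge 2$ on $\SL_2(\RR)^2$. Of course $\tr w \le 2$ on $\SU_2^2$. The points $(1,1,-1)$ and $(3,3,7)$ are smooth points of the surface $K=0$. So arbitrarily close to each of them there is a smooth real point of the surface at which $q \ne 0$. By Fact 4, $p-2$ changes sign across the surface at the first of these points and does not at the second. Thus $e$ is both odd and even, a contradiction.
\end{proof}

\begin{lem} \label{lem-sl4}
The functions $c_1 \circ f_4$, $c_2 \circ f_4$, $c_3 \circ f_4$ have $\nu_2$-degrees $N$, $2N$, $N$, and their leading coefficients are algebraically independent.
\end{lem}

\begin{proof}
For $2d$ independent matrices $A_{\pm 1}, \dots, A_{\pm d} \in \SL_2$, set
$$B=A_{j_1} \cdots A_{j_N}, \qquad B'=A_{-j_N} \cdots A_{-j_1}.$$
Identify $\CC^4$ with $\CC^2 \otimes \CC^2$ so that $\nu_2=\nu_1 \otimes 1$, and take
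$$x_i=(a_i \otimes 1) \, \nu_2(s) \diag(A_i, A_{-i}^{-1}) \, (b_i \otimes 1), \qquad a_i, b_i \in \SL_2.$$
In the notation of Lemma \ref{lem-sl2}, the coefficient of $s$ in $x_j$ is $M_j \otimes A_j$ for all $j$. So the coefficient of $s^N$ in $w(x)$ is $M_{j_1} \cdots M_{j_N} \otimes B$, whose nonzero eigenvalues are those of $\kappa B$. We have $c_3 \circ f_4=\tr w^{-1}$, and $w$ and $w^{-1}$ have the same trace on $\SL_2$. Hence the coefficients of $s^N$, $s^{2N}$, $s^N$ in the three functions are
$$\kappa \tr B, \qquad \kappa^2, \qquad \kappa \tr B'.$$
Here $\kappa$ depends only on the $a_i, b_i$. It is not constant, because replacing each $a_i$ by $a_i \nu_1(z)$ multiplies it by $z^N$. So it suffices to show that $(\tr B, \tr B'): \SL_2^{2d} \to \Af^2$ is dominant.

If $A_{-i}=A_i^{-1}$ for all $i$, then $B=w(A)$ and $B'=B^{-1}$. So the closure of the image, which is irreducible, contains the diagonal. It remains to find one point with $\tr B \ne \tr B'$.

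Take $A$ as in Lemma \ref{lem-ell}, and set $A_{-i}=A_i^{-1}$ and $g=w(A)$. Let $J=\left(\begin{smallmatrix} 0 & -1 \\ 1 & 0 \end{smallmatrix}\right)$ and replace each of the $2d$ matrices $A_j$ by $A_j \exp(\theta J)$. The derivative of $\tr B$ at $\theta=0$ is a sum of $N$ terms $\tr(g' J)$ with $g'$ conjugate to $g$ in $\SL_2(\RR)$. Such a term vanishes only if $g'$ is symmetric, which is impossible since the eigenvalues of $g$ are not real. The conjugacy class of $g$ is connected, so all the terms have the sign of $\tr(gJ)$. In the same way, the derivative of $\tr B'$ has the sign of $\tr(g^{-1} J)=-\tr(gJ)$. Thus $\tr B \ne \tr B'$ for small $\theta \ne 0$.
\end{proof}

\subsection{Contracted divisors}
Let $n \ge 3$. For a prime element $h \in \CC[V_n]$, we denote by $Z(h)$ the closure of the image of $\{h=0\}$ under $f_n$. We call $h$ {\it contracted} if $\dim Z(h) \le n-3$.

\begin{lem} \label{lem-contr}
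Let $h$ be contracted and $k \in \{1, 2\}$ with $2k<n$. Then the restriction of $h$ to $V_{2k} \times V_{n-2k}$ is nonzero and has positive $\nu_k$-degree. In particular, it depends on the first factor.
\end{lem}

\begin{proof}
Give $c_j$ the weight $e_j=\min(j, k, n-j)$. If $Q \in \CC[Y_n]$ has weighted degree $e$, then $\deg_{\nu_k}(Q \circ f_n) \le eN$.

Let $\gamma_1, \dots, \gamma_{2k-1}$ be the leading coefficients of the components of $f_{2k}$, and $\eta_1, \dots, \eta_{n-2k-1}$ be the components of $f_{n-2k}$. Together they are algebraically independent, by Lemma \ref{lem-sl2}, Lemma \ref{lem-sl4} and Fact 1. On $V_{2k} \times V_{n-2k}$, the polynomial $f_n$ is the product of $f_{2k}$ and $f_{n-2k}$. So the coefficients of $s^{e_j N}$ in the restrictions of the $c_j \circ f_n$ are, in order,
$$\gamma_1, \dots, \gamma_k, \quad \gamma_k \eta_1, \dots, \gamma_k \eta_{n-2k-1}, \quad \gamma_k, \dots, \gamma_{2k-1}.$$
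The values of this vector are dense in the hyperplane $c_k=c_{n-k}$, which has dimension $n-2$.

The top weighted forms of the elements of the ideal of $Z(h)$ define a set of dimension $\dim Z(h) \le n-3$. Hence this ideal contains some $Q$, of weighted degree $e$ say, whose top form does not vanish on the hyperplane. The restriction of $Q \circ f_n$ then has degree $eN$, and so has the same degree as $Q \circ f_n$. Since $h$ divides $Q \circ f_n$, the lemma follows from (iii) and (ii).
\end{proof}

\begin{cor} \label{cor-contr}
Let $h$ be contracted. Then $Z(h) \subset H_2$. If also $Z(h) \subset H_a$ for some $a \ne 2, n-2$, then $Z(h)=Z_a$.
\end{cor}

\begin{proof}
By Lemma \ref{lem-contr} with $k=1$, some component of the zero set of $h$ in $V_2 \times V_{n-2}$ dominates $V_{n-2}$. Consider the torus of all
$$(\lambda, \lambda^{-1}, \mu_1, \dots, \mu_{n-2}), \qquad \mu_1 \cdots \mu_{n-2}=1.$$
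By Fact 1, it has an irreducible closed subvariety $S$ which maps into $Z(h)$ and dominates the torus of all $(\mu_i)$. Since $\dim S \ge n-3$ and the map to $Y_n$ is finite, $S$ maps onto $Z(h)$. So $Z(h) \subset H_2$ and $\dim Z(h)=n-3$.

If $Z(h) \subset H_a$, then a product of $a$ of the coordinates is identically $1$ on $S$. No proper nonempty product of the $\mu_i$ has this property. Since $a \ne 2, n-2$, the product involves exactly one of $\lambda, \lambda^{-1}$. Thus $Z(h) \subset Z_a$, and the dimensions agree.
\end{proof}

\subsection{Characteristic polynomials of word values}
As in Borel's proof of Fact 1, we argue by induction, using the subgroup $\SL_{n-1}$ of $\SL_n$.

\begin{thm} \label{thm-char}
If $n \ne 3$, then $f_n$ omits no divisor. A divisor omitted by $f_3$ meets the line $H_1$ in exactly one point.
\end{thm}

\begin{proof}
For $n=2$, no function $t-t_0$ is a unit, so $f_2$ is surjective. If $w \notin [F_d, F_d]$, then $w$ specializes to a nontrivial power of one variable, and again $f_n$ is surjective. So we assume that $n \ge 3$ and $w \in [F_d, F_d]$.

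Suppose that $f_n$ omits $C=\{P=0\}$. Then every prime factor of the nonconstant function $P \circ f_n$ is contracted. Let $h$ be the product of the distinct prime factors. We make three observations.

\smallskip
(a) {\it If $k \in \{1,2\}$ and $2k<n$, then $P \circ m_{2k}$ depends on the first factor of $Y_{2k} \times Y_{n-2k}$.} This follows from Lemma \ref{lem-contr}.

\smallskip
(b) {\it If a nonzero $R \in \CC[Y_n]$ vanishes on $H_2$, then $\deg_\nu h<\deg_\nu(R \circ f_n)$ for all nontrivial $\nu$.} Indeed, $R \circ f_n=hg$ for some $g \ne 0$, by Corollary \ref{cor-contr}. The left side vanishes on $V_2 \times V_{n-2}$ and $h$ does not. So $g$ is not constant, and we apply (ii).

\smallskip
(c) {\it Let $a \ne 2, n-2$ and let $D$ be a component of the divisor $m_a^{-1}(C)$. If $f_a \times f_{n-a}$ does not omit $D$, then $m_a(D)=Z_a$.} Indeed, a dense subset of $m_a(D)$ lies in $f_n(V_n) \cap C$. So $m_a(D) \subset Z(h')$ for some prime factor $h'$ of $h$. Since $\dim m_a(D)=n-3$, the two sets are equal, and we apply Corollary \ref{cor-contr}.

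\medskip
{\it The case $n=3$.} Here $H_1=H_2$ is the line $c_1=c_2$. By (b), $\deg_{\nu_1} h<N$. By (a), $C$ meets this line in $q \ge 1$ points. Lemma \ref{lem-count} gives $(q-1) N<N$, so $q=1$.

\medskip
{\it The case $n=4$.} Here $H_2$ is the plane $c_1=c_3$. By (b),
$$\deg_{\nu_1} h<N, \qquad \deg_{\nu_2} h<N.$$
By (a), $P \circ m_2$ has an irreducible factor that involves $t$. By Lemma \ref{lem-count} and the first inequality, this factor is $t-t_0$ for some $t_0 \in \CC$. So $C$ contains every polynomial in $Y_4$ that is divisible by $X^2-t_0 X+1$.

Now let $\phi: \SL_2 \times \SL_2 \to \SL_4$ be the tensor product. The image of a pair with traces $t, t'$ has characteristic polynomial $(X^2-t_1 X+1)(X^2-t_2 X+1)$, where
\begin{equation} \label{eq-tensor}
t_1+t_2=t t', \qquad t_1 t_2=t^2+t'^2-4.
\end{equation}
These polynomials are dense in $H_2 \ne C$, so $\phi^* h \ne 0$. Also $\phi^* h$ vanishes wherever
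$$(t_1-t_0)(t_2-t_0)=t^2+t'^2-t_0 t t'+t_0^2-4$$
does. This polynomial is monic in each variable, so its irreducible factors involve both $t$ and $t'$. By Lemma \ref{lem-count}, $\deg_{\nu_2} h \ge N$, a contradiction.

\medskip
From now on $n \ge 5$, and we assume the theorem for $4, \dots, n-1$. By (c) with $a=1$,
\begin{equation} \label{eq-ind}
C \cap H_1=\varnothing \quad \text{or} \quad C \cap H_1=Z_1.
\end{equation}
In particular, no polynomial in $C$ has $1$ as a simple root. It follows that
\begin{equation} \label{eq-Za}
Z_a \not\subset C \qquad \text{for } 3 \le a \le n-3.
\end{equation}
To see this, take $\lambda_3=1$, take $\lambda_4, \dots, \lambda_n$ general with product $1$, and set $\lambda_1=\lambda_2^{-1}=\lambda_4 \cdots \lambda_{a+1}$. This is a point of $Z_a$ with $1$ as a simple root.

Suppose that $n \ne 6$. By (a), $P \circ m_4$ has an irreducible factor that depends on $Y_4$. By the case $n=4$, its zero set is not omitted by $f_4 \times f_{n-4}$. So $Z_4 \subset C$ by (c). For $n \ge 7$ this contradicts (\ref{eq-Za}). Only $n=5$ and $n=6$ remain.

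\medskip
{\it The case $n=5$.} We have just shown that $C$ contains $Z_4=Z_1$. Let
$$M=\{\diag(z I_2, g) \mid z \in \CC^*, \ g \in \mathrm{GL}_3, \ z^2 \det g=1\}.$$
This is the centralizer of $\SL_2 \times 1$ in $\SL_5$, and it is connected. Since $w \in [F_d, F_d]$, we have $f_5(M^d) \subset Z_1$. So some prime factor $h'$ of $h$ vanishes on $M^d$. Set $\Gamma=\{1\} \times V_3 \subset M^d$. The image of $\Gamma$ is dense in $Z_1$, so $Z(h')=Z_1$. Let $p_0, p_1 \in \CC[V_5]$ be the value and the derivative of the polynomial $f_5$ at $X=1$. Then
$$p_0=h' g_0, \qquad p_1=h' g_1$$
for some $g_0, g_1 \in \CC[V_5]$.

We claim that $g_0$ vanishes on $\Gamma$ and that $g_1$ does not vanish identically on $\Gamma$. On $V_1 \times V_4$ we have $p_0=0$ and $p_1 \ne 0$. So $g_0=0$ on $V_1 \times V_4$, which contains $\Gamma$. Next, $h'$ is invariant under conjugation by Fact 2. At a point of $M^d$, the differential $dh'$ is therefore invariant under $\SL_2 \times 1$. It vanishes on the invariant tangent vectors, since these are tangent to $M^d$. Hence $dh'=0$ there, and $h'$ vanishes to order at least $2$ at each point of $\Gamma$. On the other hand, by (\ref{eq-tensor}),
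$$p_1\bigl(1 \oplus (x \otimes x')\bigr)=(2-t_1)(2-t_2)=\bigl(t(x)-t(x')\bigr)^2$$
for $x, x' \in V_2$. If $dt \ne 0$ at $x$, it follows that $p_1$ vanishes to order at most $2$ at $1 \oplus (x \otimes x)$. This point is conjugate to $1 \oplus 1 \oplus \mathrm{Sym}^2 x \in \Gamma$. So $g_1$ is nonzero at the latter point, and the claim is proved.

On $V_2 \times V_3$ we have $f_5=(X^2-tX+1) \psi(X)$, where $\psi=f_3$. Thus
$$p_0=(2-t) \psi(1), \qquad p_1=(2-t) \bigl(\psi(1)+\psi'(1)\bigr).$$
Cancelling $2-t$ in the identity $g_0 p_1=g_1 p_0$, we obtain
$$g_0 \bigl(\psi(1)+\psi'(1)\bigr)=g_1 \psi(1)$$
on $V_2 \times V_3$. By the claim, $\psi(1)=0$ on $\Gamma$. This contradicts the dominance of $f_3$.

\medskip
{\it The case $n=6$.} By (c) and (\ref{eq-Za}), every component of $m_3^{-1}(C)$ is omitted by $f_3 \times f_3$. Up to the order of the factors, it has the form $C' \times Y_3$ with $C'$ omitted by $f_3$. Then $C'$ contains a polynomial that does not vanish at $1$, so $C$ contains a polynomial with $1$ as a simple root. This is impossible. Therefore $C \cap H_3=\varnothing$. Since $(X-1)^6 \in Z_1 \cap H_3$, we also have $C \cap H_1=\varnothing$ by (\ref{eq-ind}).

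By (a), $P \circ m_2$ has an irreducible factor $\Phi(t, \psi)$, where $\psi \in Y_4$. As $C$ misses $H_1$, the function $\Phi(2, \psi)$ has no zero, and so is a constant $c$. Let $\mu_1, \dots, \mu_4$ be the roots of $\psi$ and set $\theta=\mu_1 \mu_2+\mu_3 \mu_4$. The polynomial $(X^2-\theta X+1) \psi$ has the roots $\mu_1, \mu_2, \mu_3 \mu_4$, so it lies in $H_3$. Hence $\Phi(\theta, \psi)$ has no zero on the torus $\mu_1 \mu_2 \mu_3 \mu_4=1$, and is a scalar multiple of a character. It is invariant under the Klein four-group, which permutes the $\mu_i$ transitively. So it is constant, and its value at $\mu=(1,1,1,1)$ is $c$.

Thus for general $\psi$, the nonzero polynomial $\Phi(t, \psi)-c$ in $t$ has the four distinct roots
$$2, \qquad \mu_1 \mu_2+\mu_3 \mu_4, \qquad \mu_1 \mu_3+\mu_2 \mu_4, \qquad \mu_1 \mu_4+\mu_2 \mu_3.$$
So $\Phi$ has degree at least $4$ in $t$, and $\deg_{\nu_1} h \ge 4N$ by Lemma \ref{lem-count}.

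Now apply (b) to the function $R$ given by
$$\det(1-\Lambda^2 g)=\sum_j (-1)^j \tr(g, \Lambda^j \Lambda^2 \CC^6).$$
The nonzero weights of $\nu_1$ on $\Lambda^2 \CC^6$ are $1$ and $-1$, each with multiplicity $4$. By (iv), $\deg_{\nu_1}(R \circ f_6) \le 4N$. So $\deg_{\nu_1} h<4N$, a contradiction.
\end{proof}

\subsection{The discriminant}
Let $G$ be simply connected. We call a prime divisor $C \subset T/W$ {\it good} if for general $c \in C$, the regular elements of $\chi^{-1}(c)$ are values of $w$, and {\it bad} otherwise. A divisor omitted by $w: G^d \to G$ is stable under conjugation. By Facts 2 and 3, it has the form $\chi^{-1}(C)$ with $C$ bad.

The locus where $\chi \circ w$ is a submersion has open image in $T/W$, and on it $w$ takes regular values. So $C$ is good as soon as $\chi \circ w$ is a submersion at one point over $C$.

Let $\delta \in \CC[Y_n]$ be the discriminant. Away from $\delta=0$, a matrix is determined up to conjugacy by its characteristic polynomial. For the divisor $\delta=0$ we need a separate argument. Its local part is the calculation behind the Reid--Tai criterion \cite{Re}, \cite{Ta}.

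\begin{lem} \label{lem-disc}
Let $n \ge 2$ and let $\varphi: \Af^m \to Y_n$ be a dominant morphism. Then $\varphi$ is a submersion at some point where $\delta \circ \varphi=0$.
\end{lem}

\begin{proof}
Set $r=n-1$. After restricting to an affine subspace, we may assume that $m=r$. Let $J \ne 0$ be the Jacobian determinant of $\varphi$. Let $\lambda_1, \dots, \lambda_n$ be the roots of the polynomial $\varphi(z)$ in a splitting field over $\CC(z_1, \dots, z_r)$, and write
$$\omega=\frac{d \lambda_1}{\lambda_1} \wedge \dots \wedge \frac{d \lambda_r}{\lambda_r}=u \, dz_1 \wedge \dots \wedge dz_r.$$
Since $dc_1 \wedge \dots \wedge dc_r=\pm \prod_{i<j}(\lambda_i-\lambda_j) \, \omega$, we have $u^2=J^2/(\delta \circ \varphi)$.

On the normalization of $\mathbb P^r$ in the splitting field, take a prime divisor over the hyperplane at infinity. Along it, $\omega$ has at most a simple pole and $z_1^{-r} dz_1 \wedge \dots \wedge dz_r$ has exactly a simple pole. So $z_1^r u$ is regular there, and $u^2$ vanishes along the hyperplane at infinity. Hence $u^2$ has a pole along some prime divisor $E \subset \Af^r$.

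Near a general point of $E$, choose analytic coordinates $v_1, \dots, v_r$ centered at that point, with $E=\{v_1=0\}$. The $\lambda_i$ are holomorphic functions of a root of $v_1$ and of $v_2, \dots, v_r$. The monodromy around $E$ is a permutation $\sigma$ of the $\lambda_i$, and $\sigma \ne 1$ because $\omega$ is not holomorphic. The functions $\ell_i=\log(\lambda_i/\lambda_i(0))$ have sum zero and are permuted by $\sigma$. Choose a basis $y_1, \dots, y_r$ of the linear forms on $\{\sum \ell_i=0\}$ that diagonalizes $\sigma$. Then
$$y_j=v_1^{\beta_j} g_j, \qquad 0 \le \beta_j<1,$$
with $g_j$ holomorphic. A cycle of $\sigma$ of length $e$ contributes $(e-1)/2$ to $\beta=\sum \beta_j$. Now $\omega$ is a constant multiple of $dy_1 \wedge \dots \wedge dy_r$, which is $v_1^{\beta-1}$ times a holomorphic form. Therefore $\beta<1$, and $\sigma$ is a transposition, say $(12)$.

We may take $y_1=\ell_1-\ell_2$, so that $\beta_1=1/2$ and $\beta_j=0$ for $j>1$. Since $u^2$ has a pole, the form $g_1 \, dv_1 \wedge dy_2 \wedge \dots \wedge dy_r$ does not vanish along $E$, and the pole is simple. So $(\lambda_1-\lambda_2)^2$ has a simple zero along $E$, and $E$ maps onto a set with nonempty interior in the hypersurface $\lambda_1=\lambda_2$ of the torus. In particular, no other difference $\lambda_i-\lambda_j$ vanishes along $E$. Thus $\delta \circ \varphi$ has a simple zero along $E$, and $J$ does not vanish along $E$.
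\end{proof}

\begin{cor} \label{cor-sln}
For $\SL_n$ with $n \ge 4$, every prime divisor is good. For $\SL_2$, there is at most one bad divisor, and it is $t=2$ or $t=-2$.
\end{cor}

\begin{proof}
By Theorem \ref{thm-char}, a bad divisor is a component of $\delta=0$. By Fact 2 and Lemma \ref{lem-disc}, at least one component is good. For $n \ge 3$, there is only one component.
\end{proof}

\begin{lem} \label{lem-sp4}
For $\Sp_4$, the image $C$ in $T/W$ of the kernel of a short root is good.
\end{lem}

\begin{proof}
An element of $\Sp_4$ has characteristic polynomial $(X^2-t_1 X+1)(X^2-t_2 X+1)$, and $C$ is the smooth curve defined by
$$(t_1-t_2)^2=c_1^2-4 c_2+8.$$
Let $p$ be the pullback of this function under $\chi \circ w$. Its restriction to $(\SL_2 \times \SL_2)^d$ is $(t-t')^2$. For the cocharacter $\nu_1$ of the first factor, $p$ has degree at most $2N$ and its restriction has degree $2N$. By (ii) and (iii), every prime factor of $p$ restricts to a nonconstant factor of $(t-t')^2$.

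The function $t-t'$ is squarefree, because its differential vanishes only in codimension at least two. So the prime factors of $p$ have multiplicity at most $2$. If all have multiplicity $2$, then $p=g^2$, where $g$ is invariant under conjugation and restricts to $t-t'$. This is impossible, since an element of $\Sp_4$ interchanges the two factors $\SL_2$.

So $p$ has a simple zero along some prime divisor $E$. This divisor contains a component of $\{t=t'\}$, and $t$ is not constant on that component for dimension reasons. Hence $E$ dominates $C$, and $\chi \circ w$ is a submersion at a general point of $E$.
\end{proof}

\subsection{The image of a word map}
We pass to the other groups by means of subgroups of maximal rank, as in \cite{Bo} and \cite{GKP1}. We count $\SL_2=\Sp_2$ among the symplectic groups.

\begin{thm} \label{thm-main}
Let $G$ be a connected semisimple group with no simple factor of type $A_2$. Then the following are equivalent:

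(1) For every nontrivial word $w \in F_d$, the complement of $w(G^d)$ has codimension at least two in $G$.

(2) The group $G$ has no direct factor $\Sp_{2n}$, $n \ge 1$.
\end{thm}

\begin{proof}
We first show that if $G$ is simple and simply connected, then every prime divisor $C \subset T/W$ is good, except possibly for one of the two divisors $\det(g-1)=0$ and $\det(g+1)=0$ when $G=\Sp_{2n}$. By Corollary \ref{cor-sln}, we may assume that $G$ is not of type $A$.

Let $S \subset T$ be a prime divisor over $C$. Let $H$ be the simply connected cover of a semisimple subgroup of $G$ containing $T$, with maximal torus $T_H$ and Weyl group $W_H$. Suppose that every root of $G$ which is trivial on $S$ is a root of $H$, and that some prime divisor $S' \subset T_H$ over $S$ has good image in $T_H/W_H$. By Fact 3, a regular element of $H$ with general semisimple part in $S'$ maps to a regular element of $G$. So $C$ is good.

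The root system $D_n$, $n \ge 2$, contains a subsystem of rank $n$ that is a product of copies of $D_2=A_1 \times A_1$ and $D_3=A_3$. We also have the closed subsystems
\begin{gather*}
B_n \supset B_1 \times D_{n-1} \ (n \ge 3), \qquad C_n \supset C_1^n, \qquad E_6 \supset A_1 \times A_5, \\
E_7 \supset A_7, \qquad E_8 \supset A_8, \qquad F_4 \supset B_4, \qquad G_2 \supset A_1 \times A_1.
\end{gather*}
Thus we can choose $H$ to be a product of groups $\SL_l$ with $l \ne 3$. Except in type $C_n$, this $H$ has roots of each length that occurs in $G$. A bad divisor for a product is pulled back from a bad divisor for one of the factors. So by Corollary \ref{cor-sln}, each bad divisor for $H$ comes from the kernel of a root, and the kernel of each root has a component with good image.

If no root is trivial on $S$, it follows that $C$ is good. Otherwise $S$ is a component of $\ker \alpha$ for a root $\alpha$, unique up to sign, which we may replace by a $W$-conjugate. Unless $\alpha$ is a long root of $C_n$, it is primitive in the weight lattice. In that case $S=\ker \alpha$, and every component of the kernel of $\alpha$ in $T_H$ maps onto $S$. So $C$ is good if $G$ is not of type $C_n$. For a short root of $C_n$, we use instead $H=\Sp_4 \times \SL_2^{n-2}$ and Lemma \ref{lem-sp4}. For a long root of $C_n$, the two components of $\ker \alpha$ give the two divisors named above, and $H=\SL_2^n$ shows that at least one of them is good. This proves the assertion.

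Now let $G=\tilde G/Z$, with $\tilde G$ simply connected and $Z$ central. Suppose that $w$ omits a divisor of $G$. Then $w$ omits every component of its preimage in $\tilde G$. Such a component is defined by $\det(g-\epsilon)=0$, $\epsilon=\pm 1$, on some factor $\Sp_{2n}$ of $\tilde G$. Its translates under $Z$ are omitted, while the divisor $\det(g+\epsilon)=0$ is not. So $Z$ projects trivially to this factor, which is therefore a direct factor of $G$. Thus (2) implies (1).

Conversely, a general $g \in \Sp_{2n}$ with $\det(g+1)=0$ has a single Jordan block for the eigenvalue $-1$, of size $2$. A square root of $g$ would act on the corresponding symplectic plane with determinant $1$, hence with the two distinct eigenvalues $\pm \sqrt{-1}$. Then $g$ would be semisimple on this plane. So the word $x^2$ omits a divisor of $\Sp_{2n}$, and (1) implies (2).
\end{proof}

\begin{cor}
Let $G$ be $\SL_n$ with $n \ge 4$, or an adjoint semisimple group with no simple factor of type $A_2$. Then for every nontrivial word $w$, the elements of $G$ that are not values of $w$ lie in a closed subset of codimension at least two.
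\end{cor}

\begin{proof}
These groups satisfy condition (2) of Theorem \ref{thm-main}.
\end{proof}

Every nontrivial conjugacy class of $\PGL_2$ has codimension one, so in rank one the corollary says that $w$ is surjective. In general the bound cannot be improved. Let $s$ be an involution in the group of type $G_2$ and $u$ be a regular unipotent element of its centralizer $(\SL_2 \times \SL_2)/\{\pm 1\}$. The centralizer of $su$ is the product of $\{1, s\}$ and a unipotent group of dimension two. So the class of $su$ has codimension two and contains no square.

\end{document}
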